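# Prescribed contact and class groups of unbounded m-rank in degrees prime to m

Claude

*Autonomous unpublished manuscript*

**Abstract.** A folklore conjecture says that for all $m,d>1$ the $m$-rank of the class group is unbounded among number fields of degree $d$. No case with $\gcd(m,d)=1$ appears to have been known. For every $m$, and over every number field, we prove it for infinitely many $d$ prime to $m$. The cases obtained include $(m,d)=(3,10)$ and $(2,15)$, and the prime degree $d=1093$ for $m=3$. The method resembles, for rings of integers, the construction of torsion divisors by prescribed contact that Kühn and Müller used for $K_2$ of curves.

## 1. Introduction

For a finite abelian group $A$, let $\operatorname{rk}_m A$ be the largest $t$ such that $(\mathbb Z/m)^t$ embeds in $A$. Throughout, $k$ is a number field with $r$ archimedean places, and $m>1$.

**Conjecture $\mathrm C(k,m,d)$** ([BG, Conj. 1.2]; [GL1, Conj. 1.1] for $k=\mathbb Q$). *For $d>1$, $\operatorname{rk}_m\operatorname{Cl}(L)$ is unbounded as $L$ runs through the extensions of $k$ of degree $d$.*

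### Previous results

When $m\mid d$, the conjecture follows from genus theory (Gauss, Brumer [Br], Roquette–Zassenhaus [RZ]). Bilu and Gillibert [BG] and Gillibert and Levin [GL1] record that for coprime $m$ and $d$ "there is not a single case" where it is known. I know of no later case.

The known lower bounds in the coprime case depend only on $m$ and $d$. Over $\mathbb Q$, the best general results give infinitely many fields of degree $d$ with $m$-rank at least

- $\lfloor d/2\rfloor+1$ (Nakano [Na]);
- $\big\lceil\lfloor\frac{d+1}2\rfloor+\frac d{m-1}-m\big\rceil$, for $d>(m-1)^2$ (Levin [Le]).

For $(m,d)=(3,10)$, $(2,15)$ and $(3,1093)$, these give $7$, $21$ and $1091$. Larger constants are known in a few small degrees, such as $2$-rank $11$ for cubic fields [GL2].

### New results

Put
$$d(m)=\begin{cases}(m+1)(m+2)/2&m\text{ odd},\\(m+1)(2m+1)&m\text{ even}.\end{cases}$$
Then $d(m)\equiv1\pmod m$. For example, $d(2)=15$, $d(3)=10$, $d(5)=21$ and $d(7)=36$. Write $D_L$ for the absolute value of the discriminant of $L$.

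**Theorem A.** *For every $k$ and $m$, $\mathrm C(k,m,d)$ holds whenever $d(m)\mid d$. More precisely, there are $c>0$ and infinitely many $L/k$ of degree $d$ with*
$$\operatorname{rk}_m\operatorname{Cl}(L)\ge c\,\frac{\log D_L}{\log\log D_L}.$$

This is the rate of growth that genus theory gives when $m\mid d$.

**Theorem B.** *Let $\ell$ be a prime and let $f\ge1$ satisfy $\ell^f\equiv1\pmod m$. For every $k$, $\mathrm C(k,m,d)$ holds whenever $\ell^{2f+1}\mid d$. Moreover, it holds whenever $d$ is divisible by the $2m$-th power of an integer greater than $1$.*

So, for given $m$, the conjecture holds for all sufficiently high powers of any degree.

**Theorem C.** *For every $k$, $\mathrm C(k,3,d)$ holds for the prime $d=1093$.*

The conjecture for all pairs $(m,d)$ is not proved here. In particular, these results say nothing about quadratic or cubic fields.

### The method

Kühn and Müller [KM] first choose auxiliary lines or conics and prescribe how they are to meet a curve. They then solve linear equations for the curve, and read off torsion divisors from quotients of the auxiliary equations. For instance, two flex tangents of a quartic through a common point $R$ of the curve cut out $3P+R$ and $3Q+R$, so $P-Q$ is $3$-torsion [KM, §5]. The order $3$ is prime to the degree $4$, because the residual point cancels.

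We impose a similar configuration on the arithmetic curve $\operatorname{Spec}\mathcal O_L$, above many primes at once, by solving congruences. Section 2 shows that each configuration adds $1$ to the rank, up to a bounded total loss.

We use two standard facts.

**(F1)** The $m$-rank of a finite abelian group does not increase on passing to a subgroup or a quotient. It drops by at most $c$ on dividing by a subgroup with $c$ generators.

**(F2)** If $L'/L$ is totally ramified at some finite prime, the norm $\operatorname{Cl}(L')\to\operatorname{Cl}(L)$ is surjective, by class field theory.

Taking $L'=L(q^{1/j})$, with $q$ a rational prime unramified in $L$, shows that $\mathrm C(k,m,d)$ implies $\mathrm C(k,m,jd)$.

## 2. The contact criterion

Let $F/k$ be Galois with group $G$. Let $X$ be a transitive $G$-set of size $d$, and let $L$ be the fixed field of a point stabilizer. We identify $X$ with the set of $k$-embeddings $x:L\to F$.

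Fix $\sigma\in G$ of order $e$. A prime $\mathfrak p$ of $k$ has **type $\sigma$** if some prime $\mathfrak P\mid\mathfrak p$ of $F$ has decomposition group and inertia group both equal to $\langle\sigma\rangle$.

Let $\Omega$ be the set of $\sigma$-orbits on $X$. For such a $\mathfrak P$, the primes of $L$ above $\mathfrak p$ are the $\mathfrak q_O=x^{-1}(\mathfrak P)$, where $x\in O\in\Omega$. The ramification index of $\mathfrak q_O$ over $\mathfrak p$ is $|O|$. Thus $\mathbb Z^\Omega$ is the group of fractional ideals of $L$ supported above $\mathfrak p$.

For $\lambda\in\mathbb Z^X$ and $b\in\mathbb Z^\Omega$, define $\bar\lambda\in\mathbb Z^\Omega$ and $b^\sharp\in\mathbb Z^X$ by
$$\bar\lambda(O)=\sum_{x\in O}\lambda(x),\qquad b^\sharp(x)=\frac e{|O|}\,b(O)\quad(x\in O).$$
With $\Sigma=1+\sigma+\dots+\sigma^{e-1}$, we have
$$(\bar\lambda)^\sharp=\Sigma\lambda.\tag{1}$$

Let $\Lambda\subset\mathbb Z^X$ be a $G$-stable subgroup that is *saturated*, meaning that $\mathbb Z^X/\Lambda$ is torsion-free. It plays the role of the system of auxiliary curves, and $\bar\lambda$ is the divisor cut out by $\lambda$. Define the **contact group**
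$$C=\mathbb Z^\Omega/\bar\Lambda.$$

**Proposition 1.** *Suppose that $C$ has an element of order $m$, and that $t$ distinct primes of $k$ have type $\sigma$. Put $\rho=d-\operatorname{rank}\Lambda$. Then*
$$\operatorname{rk}_m\operatorname{Cl}(L)\ge t-(r+1)\rho.$$

When $\Lambda$ consists of the constant functions, this is the classical argument of [RZ]. Step 2 below is an explicit form of the Kottwitz homomorphism for the torus with cocharacter lattice $\mathbb Z^X/\Lambda$, but no theory of tori is needed.

*Proof.* Let $\Lambda^\perp\subset\mathbb Z^X$ be the orthogonal complement for the dot product. It is $G$-stable of rank $\rho$. Since $\Lambda$ is saturated, $\Lambda^{\perp\perp}=\Lambda$.

For $w\in\mathbb Z^X$, $\beta\in L^\times$ and a fractional ideal $\mathfrak a$ of $L$, put
$$\beta^w=\prod_x x(\beta)^{w(x)},\qquad \mathfrak a^w=\prod_x\big(x(\mathfrak a)\mathcal O_F\big)^{w(x)}.$$
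For $g\in G$ we have $g(\beta^w)=\beta^{gw}$, and likewise for ideals.

Choose $\mathfrak P_i$ as in the definition above each of the given primes $\mathfrak p_1,\dots,\mathfrak p_t$. Let $b_i(\mathfrak a)\in\mathbb Z^\Omega$ be the part of $\mathfrak a$ above $\mathfrak p_i$. Then
$$v_{\mathfrak P_i}(\mathfrak a^w)=w\cdot b_i(\mathfrak a)^\sharp.\tag{2}$$
Let $I$ be the group of fractional ideals $\mathfrak a$ with $\mathfrak a^w=(1)$ for all $w\in\Lambda^\perp$. Define
$$\kappa:I\to C^t,\qquad\mathfrak a\mapsto\big(b_i(\mathfrak a)\bmod\bar\Lambda\big)_i.$$

*Step 1: $\kappa(I)$ contains $(C_{\rm tors})^t$.*

Suppose that $jb=\bar\lambda$ with $j\ge1$ and $\lambda\in\Lambda$. By (1), $jb^\sharp=\Sigma\lambda\in\Lambda$, so $b^\sharp\in\Lambda$. Let $\mathfrak a$ be the ideal supported above $\mathfrak p_i$ with $b_i(\mathfrak a)=b$. For $w\in\Lambda^\perp$ and $g\in G$, (2) gives
$$v_{g\mathfrak P_i}(\mathfrak a^w)=(g^{-1}w)\cdot b^\sharp=0.$$
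Hence $\mathfrak a\in I$. Its image under $\kappa$ is the class of $b$ in position $i$ and zero elsewhere.

*Step 2: if $\beta^w=1$ for all $w\in\Lambda^\perp$, then $\kappa((\beta))=0$.*

Fix $i$ and put $b=b_i((\beta))$. By (2), $b^\sharp\in\Lambda^{\perp\perp}=\Lambda$.

Homomorphisms $C\to\mathbb Q/\mathbb Z$ separate points. So it suffices to show that $z\cdot b\in\mathbb Z$ for every $z\in\mathbb Q^\Omega$ with $z\cdot\bar\Lambda\subset\mathbb Z$.

Regard such a $z$ as a $\sigma$-invariant function $\tilde z$ on $X$. The functional $\lambda\mapsto\tilde z\cdot\lambda=z\cdot\bar\lambda$ on $\Lambda$ is integer-valued and $\sigma$-invariant. Since $\Lambda$ is a direct summand of $\mathbb Z^X$, there is $w\in\mathbb Z^X$ with $w\cdot\lambda=\tilde z\cdot\lambda$ for all $\lambda\in\Lambda$.

Then $\sigma w-w\in\Lambda^\perp$, so $\sigma$ fixes $\beta^w$. The extension $F/F^{\langle\sigma\rangle}$ is totally ramified at $\mathfrak P_i$. Therefore $e$ divides
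$$v_{\mathfrak P_i}(\beta^w)=w\cdot b^\sharp=\tilde z\cdot b^\sharp=e\,(z\cdot b),$$
and so $z\cdot b\in\mathbb Z$.

*Step 3: principal ideals give boundedly many relations.*

Let $I_0\subset I$ be the subgroup of principal ideals. Each $\beta$ with $(\beta)\in I_0$ defines an element $w\mapsto\beta^w$ of
$$U=\operatorname{Hom}_G(\Lambda^\perp,\mathcal O_F^\times).$$
By Step 2, $\kappa(I_0)$ is a quotient of a subgroup of $U$.

The torsion subgroup of $U$ lies in $\operatorname{Hom}(\Lambda^\perp,\mu(F))$, so it needs at most $\rho$ generators. By Dirichlet's theorem, $\mathcal O_F^\times\otimes\mathbb R$ embeds in the permutation module on the archimedean places of $F$, and hence in $\mathbb R[G]^r$. So $U$ has rank at most $r\rho$. Thus $\kappa(I_0)$ needs at most $(r+1)\rho$ generators.

Finally, $I/I_0$ is a subgroup of $\operatorname{Cl}(L)$, and it surjects onto $\kappa(I)/\kappa(I_0)$. By Step 1, $\kappa(I)$ contains $(\mathbb Z/m)^t$. The result follows from (F1). ∎

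## 3. Two lines through a point: proof of Theorem A

Put $e=m$ if $m$ is odd and $e=2m$ if $m$ is even. Let $n=e+2\ge5$. Take $G=S_n$, let $X$ be the set of $2$-element subsets of $\{1,\dots,n\}$, and let $\sigma=(1\,2\,\cdots\,e)$. Then $|X|=d(m)$.

### The configuration

For $a\in\mathbb Q^n$ put $\lambda_a(\{i,j\})=a_i+a_j$, and let
$$\Lambda=\mathbb Z^X\cap\{\lambda_a:a\in\mathbb Q^n\}.$$
This lattice is $G$-stable and saturated, of rank $n$. If $\lambda_a\in\Lambda$, the identity
$$2a_i=(a_i+a_j)+(a_i+a_l)-(a_j+a_l)$$
shows that the $a_i$ are either all in $\mathbb Z$ or all in $\frac12+\mathbb Z$.

Consider the orbits
$$P=\{\{i,n-1\}:i\le e\},\qquad Q=\{\{i,n\}:i\le e\},\qquad R=\{\{n-1,n\}\},$$
viewed as basis vectors of $\mathbb Z^\Omega$. When $a$ is one of the last two standard basis vectors, $\bar\lambda_a$ equals
$$eP+R\qquad\text{or}\qquad eQ+R.\tag{3}$$
So $P-Q$ has finite order in $C$.

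Suppose that $j(P-Q)=\bar\lambda_a$ with $\lambda_a\in\Lambda$. The coefficient of the orbit of $\{1,2\}$ gives $2(a_1+\dots+a_e)=0$. The coefficient of $P$ then gives $j=ea_{n-1}$.

- If $e=2m$, then $j=m\cdot2a_{n-1}$ is divisible by $m$.
- If $e=m$ is odd, then $a_1+\dots+a_e=0$ forces all the $a_i$ to be integers. Again $m\mid j$.

Thus the order of $P-Q$ is a multiple of $m$, and $C$ has an element of order $m$.

### Solving for the field

Fix three distinct primes $q_1,q_2,q_3>n$ that split completely in $k$. Let $p_1,\dots,p_t$ be the first $t$ other primes that are $\equiv1\pmod e$ and unramified in $k$.

By the Chinese remainder theorem, there is a monic $h\in\mathbb Z[T]$ of degree $n$ such that
$$h\equiv(T^e-p_i)(T^2-1)\pmod{p_i^2}\qquad(1\le i\le t),$$
and such that $h$ is separable modulo $q_1,q_2,q_3$, with factorization types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$ respectively. Its coefficients can be taken at most $H=q_1q_2q_3\prod p_i^2$ in absolute value.

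Let $F$ be the splitting field of $h$ over $k$, and let $\theta_1,\dots,\theta_n$ be the roots. The Galois group contains an $n$-cycle, an $(n-1)$-cycle and a transposition, so it is $S_n$. The stabilizer of $\{1,2\}$ is a maximal subgroup, and $\theta_1+\theta_2\notin k$. Hence $L=k(\theta_1+\theta_2)$.

Let $p=p_i$. By Hensel's lemma, $h$ factors over $\mathbb Z_p$ into two linear factors with unit roots and a factor congruent to $T^e$ modulo $p$. The last factor is Eisenstein, since $v_p(h(0))=1$. It remains Eisenstein over each completion of $k$ above $p$. As $p\equiv1\pmod e$, it defines a totally ramified cyclic extension of degree $e$. The decomposition and inertia groups are therefore equal and generated by an $e$-cycle. So the primes of $k$ above $p$ have type $\sigma$.

Proposition 1 now gives
$$\operatorname{rk}_m\operatorname{Cl}(L)\ge t-(r+1)\big(d(m)-n\big).$$

For $d=j\,d(m)$, put $L'=L(q_1^{1/j})$. The prime $q_1$ is unramified in $L$. So $[L':k]=d$, and $L'$ satisfies the same inequality by (F2).

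The algebraic integer $\theta_1+\theta_2$ has conjugates of absolute value at most $2(H+1)$. Hence
$$\log D_{L'}\ll\log H\ll t\log t,$$
where the second estimate is the prime number theorem in arithmetic progressions. The implied constants depend only on $k,m,d$. It follows that $t\gg\log D_{L'}/\log\log D_{L'}$. Letting $t\to\infty$ proves Theorem A. ∎

**The geometry behind (3).** Map $\operatorname{Spec}\mathcal O_L$ to the plane by $(u,v)=(\theta_1+\theta_2,\theta_1\theta_2)$. The equation $v-\alpha u+\alpha^2$ of a line restricts to $(\theta_1-\alpha)(\theta_2-\alpha)$. Choose $\alpha\in\mathbb Z$ congruent to one of the two unit roots of $h$ modulo $p$, but not modulo $p^2$. Above $p$, the line then cuts out $eP+R$ or $eQ+R$, according to the root chosen. For $e=3$ this is the configuration of flex tangents in [KM, §5].

**Example.** Let $a$ be a squarefree integer such that $T^5-T^3+a$ has Galois group $S_5$ over $\mathbb Q$. The same argument shows that the degree $10$ field $\mathbb Q(\theta_1+\theta_2)$ has a class group of $3$-rank at least
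$$\#\{p\mid a:\ p\equiv1\bmod3\}-10.$$

## 4. Prime-power degrees: proof of Theorem B

Let $q=\ell^f$, and let $\zeta\in\mathbb F_q^\times$ have order $m$. Let $X=\mathbb F_q\times\mathbb F_q\times\mathbb F_\ell$ be the Heisenberg group with law
$$(a,b,c)(a',b',c')=\big(a+a',\ b+b',\ c+c'+\operatorname{Tr}_{\mathbb F_q/\mathbb F_\ell}(ab')\big).$$
It has order $\ell^{2f+1}$, and it is generated by the subgroups $A=\{(a,0,0)\}$ and $B=\{(0,b,0)\}$.

The automorphism $\sigma(a,b,c)=(\zeta a,\zeta^{-1}b,c)$ has order $m$ and preserves $A$ and $B$. Its fixed points are the $(0,0,c)$, and all its other orbits have size $m$. The group $G=X\rtimes\langle\sigma\rangle$ acts transitively on $X$, with $X$ acting by left translation.

### The configuration

Let $\Lambda$ consist of the sums $u+v$, where $u\in\mathbb Z^X$ is right $A$-invariant and $v\in\mathbb Z^X$ is right $B$-invariant. It is $G$-stable.

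It is also saturated. Indeed, suppose that $u+v\equiv0$ modulo a prime $p$. Then $u\bmod p$ is right invariant under both $A$ and $B$, so $u$ is congruent to a constant $c$. Thus
$$\frac{u+v}p=\frac{u-c}p+\frac{v+c}p\in\Lambda.$$

The two "lines" $A$ and $B$ meet in the identity. The function $\lambda=1_A-1_B\in\Lambda$ is $\sigma$-invariant and vanishes at every fixed point. So $\bar\lambda=m\eta$ for some $\eta\in\mathbb Z^\Omega$, and $\eta^\sharp=\lambda$.

Suppose that $j\eta=\overline{u+v}$. By (1), $j\lambda=\Sigma u+\Sigma v$, so
$$\Sigma u-j1_A=-\Sigma v-j1_B.$$
This function is right invariant under both $A$ and $B$, hence constant. Its values at $(0,0,0)$ and $(0,0,1)$ give
$$m\,u(0,0,0)-j=m\,u(0,0,1).$$
So $m\mid j$, and $\eta$ has order exactly $m$ in $C$.

### Solving for the field

We use a standard lemma on split embedding problems.

**Lemma 2.** *Let $K/k$ be Galois with group $\Gamma$. Let $S$ be a finite set of primes of $k$, and let $M$ be a finite $\mathbb F_\ell[\Gamma]$-module. Then $K$ lies in a Galois extension $K'/k$ with group $M\rtimes\Gamma$, compatibly with the projection to $\Gamma$, such that all primes of $K$ above $S$ split completely in $K'$.*

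*Proof.* Every $M$ is a quotient of a free module, so we may assume $M=\mathbb F_\ell[\Gamma]^n$. Choose primes $\mathfrak r_1,\dots,\mathfrak r_n$ of $K$ above distinct primes of $k$ that lie outside $S$ and split completely in $K$.

By the Grunwald–Wang theorem [NSW, §9.2], a character $G_K\to\mathbb Z/\ell$ can be prescribed at any finite set of places. Choose $\psi_j$ locally nontrivial at $\mathfrak r_j$, locally trivial at all the other $\gamma\mathfrak r_i$ ($\gamma\in\Gamma$), and locally trivial above $S$.

The conjugates $\gamma\psi_j$ are then linearly independent. They cut out a field $K'$, Galois over $k$, with $\operatorname{Gal}(K'/K)\cong M$ and with the required splitting. The group extension splits because $H^2(\Gamma,M)=0$. ∎

Choose distinct odd primes $p_1,\dots,p_t\equiv1\pmod m$ that are unramified in $k$. A product of Dirichlet characters of order $m$ and conductors $p_1,\dots,p_t$ defines a cyclic extension $K/k$ of degree $m$. It is totally ramified at the set $S$ of primes above the $p_i$.

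We have
$$G=\{(0,b,c)\}\rtimes\big(A\rtimes\langle\sigma\rangle\big),$$
and both $\{(0,b,c)\}$ and $A$ are elementary abelian $\ell$-groups. Two applications of Lemma 2 give a $G$-extension $F/k$ in which the primes of $K$ above $S$ split completely.

At each prime above $S$, the decomposition and inertia groups coincide and have order $m$. By the Schur–Zassenhaus theorem they are conjugate to $\langle\sigma\rangle$. So every prime of $S$ has type $\sigma$. Since $t$ is arbitrary, Proposition 1 proves $\mathrm C(k,m,\ell^{2f+1})$. Multiples of this degree follow from (F2).

### The second assertion

Suppose that $\ell^{2m}\mid d$ for some prime $\ell$. Write $m=\ell^am'$ with $\ell\nmid m'$.

If $m'>1$, let $f\le m'-1$ be the order of $\ell$ modulo $m'$. By the first assertion, there is $L_1/k$ of degree $\ell^{2f+1}$ with $m'$-rank as large as we like. If $m'=1$, take $L_1=k$.

If $a>0$, take a cyclic extension $L/L_1$ of degree $\ell^a$ with many totally ramified primes, constructed as above. Proposition 1, with $\Lambda$ the constants and $C=\mathbb Z/\ell^a$, makes its $\ell^a$-rank as large as we like. By (F2), its $m'$-rank is at least that of $L_1$. If $a=0$, take $L=L_1$.

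The $m$-rank of $\operatorname{Cl}(L)$ is therefore unbounded. The degree $[L:k]$ is a fixed divisor of $\ell^{a+2m'-1}$, and $a+2m'-1\le2m$. So it divides $d$, and (F2) completes the proof. ∎

## 5. A prime degree: proof of Theorem C

Here $G=\mathrm{PGL}_7(\mathbb F_3)$ acts on $X=\mathbb P^6(\mathbb F_3)$, which has $(3^7-1)/2=1093$ points.

### A contact criterion modulo p

Keep the general notation of §2. The next proof bounds a Selmer group from below by local factors attached to a submodule. This idea goes back to Cassels; see Koymans–Smith [KS] for a recent general treatment.

**Proposition 3.** *Let $\sigma$ have prime order $p$, and let $M_0$ be a $G$-submodule of $M=\mathbb F_p^X$. Suppose that $\varphi\in M_0$ is $\sigma$-invariant, vanishes at the fixed points of $\sigma$, and does not lie in $(\sigma-1)M_0$. If $t$ primes of $k$ have type $\sigma$, then*
$$\operatorname{rk}_p\operatorname{Cl}(L)\ge t-(r+1)d.$$

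*Proof.* The cocycle $\sigma^j\mapsto j\varphi$ defines a nonzero class $\xi\in H^1(\langle\sigma\rangle,M_0)$. Its image in $H^1(\langle\sigma\rangle,M)$ is zero, because $\varphi$ is supported on free orbits.

At a prime $v$ of type $\sigma$, inflate $\xi$ to $\xi_v\in H^1(k_v,M_0)$. Inertia surjects onto $\langle\sigma\rangle$ and inflation is injective, so $\xi_v$ is ramified. Define local conditions $W_v\subset H^1(k_v,M_0)$ as follows:

- $W_v=H^1_{\rm ur}(k_v,M_0)\oplus\mathbb F_p\xi_v$ at the $t$ given primes;
- $W_v=H^1_{\rm ur}(k_v,M_0)$ at the other finite places;
- $W_v=0$ at the archimedean places.

Let $\operatorname{Sel}\subset H^1(k,M_0)$ be the resulting Selmer group, and let $\operatorname{Sel}^*$ be the dual Selmer group. Write $h^0=\dim H^0$. The Greenberg–Wiles formula [NSW, Thm. 8.7.9] states that
$$\dim\operatorname{Sel}-\dim\operatorname{Sel}^*=h^0(k,M_0)-h^0(k,M_0^\vee(1))+\sum_v\big(\dim W_v-h^0(k_v,M_0)\big).$$
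At every finite place, $\dim H^1_{\rm ur}(k_v,M_0)=h^0(k_v,M_0)$. Hence
$$\dim\operatorname{Sel}\ge t-(r+1)\dim M_0.$$

The kernel of $H^1(k,M_0)\to H^1(k,M)$ is a quotient of $(M/M_0)^G$, so it has dimension at most $d-\dim M_0$. The image of $\operatorname{Sel}$ therefore has dimension at least $t-(r+1)d$. Since each $\xi_v$ dies in $H^1(k_v,M)$, this image consists of classes that vanish on every inertia group and at the archimedean places.

Shapiro's isomorphism $H^1(k,M)\cong\operatorname{Hom}(G_L,\mathbb F_p)$ is restriction to $G_L$, followed by evaluation at the base point of $X$. It sends these classes to everywhere unramified characters. Class field theory gives the result. ∎

Take coordinates $x_1,y_1,x_2,y_2,z_1,z_2,z_3$ on $\mathbb F_3^7$. Let $\sigma$ send $x_i$ to $x_i+y_i$ for $i=1,2$ and fix the other coordinates. It is unipotent of order $3$, with Jordan blocks of sizes $2,2,1,1,1$.

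Quadratic forms define functions on $X$, since $\mathbb F_3^\times=\{\pm1\}$, and distinct forms define distinct functions. Let $M_0$ be the module of quadratic forms, and put
$$\varphi=x_1y_2-x_2y_1.$$
This form is $\sigma$-invariant. It vanishes on the fixed locus of $\sigma$, which is $y_1=y_2=0$.

Consider the functional "coefficient of $x_1y_2$ minus coefficient of $x_2y_1$" on $M_0$. The substitution $x_i\mapsto x_i+y_i$ adds the coefficient of $x_1x_2$ to both of these coefficients. So the functional kills $(\sigma-1)M_0$. Its value on $\varphi$ is $2\ne0$.

Thus Proposition 3 applies. It remains to construct $G$-extensions of $k$ with arbitrarily many primes of type $\sigma$, which the next two lemmas do.

### A cover with the prescribed inertia

**Lemma 4.** *There is a regular Galois extension $E/\mathbb Q(T)$ with group $\mathrm{PGL}_7(\mathbb F_3)$ for which $\langle\sigma\rangle$ is an inertia group above $T=0$.*

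We follow Dettweiler and Reiter [DR] in realizing a linear group by Katz's middle convolution [Ka]. Three known results are used.

**(a) Serre's formula** [Se, Thm. 1]. Consider a quartic extension of a field of characteristic $0$, with discriminant $\delta$. Let $w_2$ be the Hasse–Witt invariant of its trace form. The obstruction to lifting the associated homomorphism into $S_4=\mathrm{PGL}_2(\mathbb F_3)$ to $\mathrm{GL}_2(\mathbb F_3)$ is the Brauer class $w_2+(2,\delta)$.

**(b) Middle convolution** ([DR]; in this form, [D, Prop. 1.4.1, Cor. 1.6.4, Lemma 1.8.1]). Let $\mathcal V$ be an absolutely irreducible local system of rank at least $2$ on $\mathbb C\setminus S$, with $S$ finite, over a field of characteristic not $2$. Let $A_s$ ($s\in S$) and $A_\infty$ be its local monodromies. Let $\mathcal K_T$ be the rank one local system of $\sqrt{T-s}$ on the $s$-line, and let $j$ denote inclusion into $\mathbb P^1$. Then the groups $H^1(\mathbb P^1,j_*(\mathcal V\otimes\mathcal K_T))$ form an absolutely irreducible local system $\mathcal H$ on $\mathbb C\setminus S$, of rank
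$$\sum_{s\in S}\operatorname{rank}(A_s-1)-\dim\ker(A_\infty+1).$$
If $A_s^2=1$ and $-1$ has multiplicity $a$ as an eigenvalue of $A_s$, then the local monodromy of $\mathcal H$ at $s$ is unipotent, with $a$ Jordan blocks of size $2$ and all others of size $1$.

**(c) McLaughlin's theorem** [Mc]. An irreducible subgroup of $\mathrm{SL}_n(\mathbb F_3)$ generated by transvections is $\mathrm{SL}_n(\mathbb F_3)$ or, for even $n$, a symplectic group.

*Proof of Lemma 4.* Consider the polynomial
$$Y^4-4Y^3+25-s^2$$
over $\mathbb Q(s)$. It is geometrically irreducible, because $Y^4-4Y^3+25$ is not a square. Its discriminant is $-256(25-s^2)^2(s^2+2)$, so $\delta=-(s^2+2)$ modulo squares.

The inertia groups are generated by transpositions at $s=\pm\sqrt{-2}$, by $3$-cycles at $s=\pm5$, and by a double transposition at $\infty$. There is no other ramification. In particular, the geometric Galois group is $S_4$.

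If $\theta$ is a root, then $1/\theta$ satisfies $(25-s^2)Z^4-4Z+1=0$. So $\operatorname{Tr}(\theta^{-1})=\operatorname{Tr}(\theta^{-2})=0$. Thus $\theta^{-1}$ is an isotropic vector orthogonal to $1$, and the trace form is $\langle1,1,-1,-\delta\rangle$. Since $(2,-1)=0$, the obstruction in (a) is
$$(-1,-\delta)+(2,\delta)=(-2,\,s^2+2).$$
This vanishes, because $s^2+2$ is the norm of $s+\sqrt{-2}$.

We therefore get a lift $G_{\mathbb Q(s)}\to\mathrm{GL}_2(\mathbb F_3)$. A lift of a double transposition has square $-1$. So the geometric image of any lift is all of $\mathrm{GL}_2(\mathbb F_3)$, which is absolutely irreducible.

Twisting by the square root of an irreducible polynomial in $\mathbb Q[s]$ changes the sign of the local monodromy at its zeros, and at no other finite point. After finitely many such twists we obtain a lisse $\mathbb F_3$-sheaf $\mathcal V$ on
$$V=\mathbb A^1_{\mathbb Q}\setminus\{0,\pm5,\pm\sqrt{-2}\}$$
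with the following local monodromies, up to conjugacy.

| Point | $A_s$ | $\operatorname{rank}(A_s-1)$ |
|---|---|---|
| $\sqrt{-2}$ | $\operatorname{diag}(1,-1)$ | 1 |
| $-\sqrt{-2}$ | $\operatorname{diag}(1,-1)$ | 1 |
| $5$ | a transvection | 1 |
| $-5$ | minus a transvection | 2 |
| $0$ | $-1$ | 2 |

Also $A_\infty^2=-1$, so $\ker(A_\infty+1)=0$.

By (b), $\mathcal H$ is irreducible of rank $7$. Its local monodromy is a transvection at $\sqrt{-2}$, and it is conjugate to $\sigma$ at $0$.

The system $\mathcal H$ is defined over $\mathbb Q$. To see this, form the étale sheaf
$$R^1\mathrm{pr}_{2*}\,j_*(\mathrm{pr}_1^*\mathcal V\otimes\mathcal K)$$
on $V$, where $j$ is the inclusion of $\{(s,T)\in V\times V:s\ne T\}$ in $\mathbb P^1\times V$ and $\mathcal K$ is the sheaf of $\sqrt{T-s}$. By base change to $\mathbb C$ and Artin's comparison theorem, it is lisse with analytification $\mathcal H$. This gives a representation $G_{\mathbb Q(T)}\to\mathrm{GL}_7(\mathbb F_3)$.

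In the geometric image, consider the normal subgroup generated by transvections. By Clifford's theorem, it decomposes $\mathbb F_3^7$ into irreducible summands of equal dimension. That dimension is not $1$, since a transvection is not diagonalizable, so it is $7$. By (c), the subgroup is $\mathrm{SL}_7(\mathbb F_3)$.

Since $\mathrm{GL}_7(\mathbb F_3)=\mathrm{SL}_7(\mathbb F_3)\times\{\pm1\}$, the geometric and arithmetic projective images both equal $\mathrm{PGL}_7(\mathbb F_3)$. The projective representation cuts out the required field $E$. ∎

### Specialization

The last lemma is a simple case of the specialization theorems of Beckmann and of König, Legrand and Neftin. We include a proof.

**Lemma 5.** *Let $E/\mathbb Q(T)$ be a regular Galois extension with group $G$, and let $\langle\sigma\rangle$ be an inertia group above $T=0$. For every number field $k$ and every $t$, there is a $G$-extension $F/k$ with at least $t$ primes of type $\sigma$.*

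*Proof.* Let $e$ be the order of $\sigma$. Embed $E$ in $\overline{\mathbb Q}((T^{1/e}))$ so that the substitutions $T^{1/e}\mapsto\zeta T^{1/e}$, for $\zeta\in\mu_e$, induce $\langle\sigma\rangle$.

Let $y$ be a primitive element of $E$ that is integral over $\mathbb Q[T]$, with minimal polynomial $\Phi(T,Y)$. Its conjugates $g(y)$ are power series in $T^{1/e}$. By Eisenstein's theorem, their coefficients lie in a number field $k'$ and are integral outside a finite set of primes. We may assume $k'\supset k(\mu_e)$.

Choose $t$ rational primes $p$ that split completely in $k'$ and at which all these coefficients are integral. By regularity, $\Phi$ is irreducible over $k$. Hilbert's irreducibility theorem gives $a\in\mathbb Z$ such that $\Phi(a,Y)$ is irreducible over $k$ and $a\equiv p\pmod{p^2}$ for each chosen $p$.

The ring $\mathcal R=k[T][g(y):g\in G]$ agrees with $k[T][y]$ after inverting the discriminant of $\Phi$, which does not vanish at $T=a$. Hence $F=\mathcal R/(T-a)$ is a field, Galois over $k$ with group $G$.

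For a chosen $p$, embed $k'$ in $\mathbb Q_p$ and let $\varpi^e=a$. The extension $\mathbb Q_p(\varpi)/\mathbb Q_p$ is cyclic and totally ramified of degree $e$. The series $g(y)$ converge at $T^{1/e}=\varpi$. This gives an embedding $F\to\mathbb Q_p(\varpi)$ under which $\operatorname{Gal}(\mathbb Q_p(\varpi)/\mathbb Q_p)$ acts on $F$ as $\langle\sigma\rangle$. The corresponding prime of $F$ has decomposition and inertia group $\langle\sigma\rangle$. ∎

Lemmas 4 and 5 and Proposition 3 give, for every $t$, an extension $L/k$ of degree $1093$ with
$$\operatorname{rk}_3\operatorname{Cl}(L)\ge t-1093(r+1).$$
This proves Theorem C. ∎

## References

[BG] Yu. Bilu and J. Gillibert, *Chevalley–Weil theorem and subgroups of class groups*, Israel J. Math. 226 (2018); arXiv:1606.03128.

[Br] A. Brumer, *Ramification and class towers of number fields*, Michigan Math. J. 12 (1965).

[D] M. Dettweiler, *On the middle convolution of local systems*, arXiv:0810.3334.

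[DR] M. Dettweiler and S. Reiter, *An algorithm of Katz and its application to the inverse Galois problem*, J. Symbolic Comput. 30 (2000).

[GL1] J. Gillibert and A. Levin, *A geometric approach to large class groups: a survey*, arXiv:1803.05800.

[GL2] J. Gillibert and A. Levin, *Elliptic surfaces over $\mathbb P^1$ and large class groups of number fields*, Int. J. Number Theory 15 (2019).

[Ka] N. Katz, *Rigid Local Systems*, Princeton University Press, 1996.

[KM] U. Kühn and J. S. Müller, *A geometric approach to constructing elements of $K_2$ of curves*, arXiv:1504.01755.

[KS] P. Koymans and A. Smith, *Tamagawa ratios and unbounded Selmer moments*, arXiv:2606.31649.

[Le] A. Levin, *Ideal class groups, Hilbert's irreducibility theorem, and integral points of bounded degree on curves*, J. Théor. Nombres Bordeaux 19 (2007), 485–499.

[Mc] J. McLaughlin, *Some groups generated by transvections*, Arch. Math. 18 (1967).

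[Na] S. Nakano, *On ideal class groups of algebraic number fields*, J. Reine Angew. Math. 358 (1985).

[NSW] J. Neukirch, A. Schmidt and K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[RZ] P. Roquette and H. Zassenhaus, *A class rank estimate for algebraic number fields*, J. London Math. Soc. 44 (1969).

[Se] J.-P. Serre, *L'invariant de Witt de la forme $\mathrm{Tr}(x^2)$*, Comment. Math. Helv. 59 (1984).
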